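\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title[Integrability of smooth functions]{Newton exponents and the critical integrability index of smooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Collins, Greenleaf and Pramanik expressed the critical integrability index of a real-analytic function as its least Newton exponent over a class of fractional coordinate systems. We decide when analyticity can be dropped. In three variables their formula holds for every $C^\infty$ function, and we obtain the optimal bound for sublevel sets, including the power of the logarithm. In four or more variables the formula is false, and the index can be irrational. In every dimension we identify the least index of a smooth function with a given Taylor series, and show that it is at least the complex log canonical threshold of the series. When the Newton exponent is at most one, we find all the indices that occur.
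\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The size of the set where a function is small governs many questions in harmonic analysis. For real-analytic functions it can be computed by resolution of singularities \cite{Hir64}. Varchenko \cite{Var76}, Phong, Stein and Sturm \cite{PSS99}, Greenblatt \cite{Gr08,Gr10}, and Collins, Greenleaf and Pramanik \cite{CGP13} made this computation explicit and related it to Newton polyhedra. The functions that arise in analysis, however, are often only smooth, and their zero sets need not admit any resolution. In this article we study three problems for such functions:
\begin{enumerate}[(i)]
\item whether Newton polyhedra still determine the critical integrability index,
\item the sharp growth rate of sublevel sets, and
\item how far a flat perturbation can change the index.
\end{enumerate}

\subsection{Description of the problems}
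Let $F$ be a real-valued $C^\infty$ function near the origin in $\R^d$ with $F(0)=0$. Throughout, $f$ is its Taylor series at the origin, and a function is \emph{flat} if this series vanishes. Set
\begin{align*}
\mu_0(F)&:=\sup\{\mu\ge0: |F|^{-\mu}\text{ is integrable on a neighborhood of }0\},\\
V(F,\e;E)&:=|\{x\in E:|F(x)|\le\e\}|.
\end{align*}
The \emph{critical integrability index} $\mu_0(F)$ is also the supremum of those $\mu$ for which $V(F,\e;U)\lesssim\e^\mu$ on some neighborhood $U$ of the origin.

By a \emph{coordinate system} we mean a map $\Phi(u)=\Theta(u_1^{1/R},\dots,u_d^{1/R})$ that is injective on $(0,1)^d$ with Jacobian bounded above and below in absolute value. Here $R\in\mathbb N$, the map $\Theta$ is smooth near $[0,1]^d$, and $\Theta(0)=0$. The systems with analytic $\Theta$ form the class $\mathcal C_\infty$ of \cite{CGP13}. The Newton polyhedron of the formal Puiseux series $f\circ\Phi$ is the convex hull of the orthants $\alpha+\R^d_{\ge0}$, where $\alpha$ runs over its exponents. The diagonal enters this polyhedron at a point $\delta^{-1}(1,\dots,1)$. We call $\delta=\delta_0(F;\Phi)$ the \emph{Newton exponent}; it is $0$ if the polyhedron is empty. We write $m_0(F;\Phi)$ for the codimension of the smallest face containing that point. Finally,
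\[ \delta_0(F):=\inf_\Phi\delta_0(F;\Phi). \]
All these quantities depend only on $f$. The main result of \cite{CGP13} (Theorems 1.1 and 1.2 there) is that
\begin{equation}\label{formula}
\mu_0(F)=\delta_0(F)
\end{equation}
for real-analytic $F$, and that the infimum is attained in a finite collection of coordinate systems constructed from $F$.

For smooth functions of two variables, Greenblatt \cite{Gr06} proved the corresponding identity with ordinary coordinates. Ikromov and M\"uller constructed adapted coordinates \cite{IM11a} and obtained sharp logarithmic factors \cite{IM11b}; see also Kamimoto \cite{Kam22}. For $d\ge3$, the exact results known to us need further hypotheses, such as convexity, nondegeneracy, or membership in a class of functions that can be resolved \cite{BM04,KN16}. The natural question is whether (\ref{formula}) holds with no hypothesis at all. The answer is yes for $d=3$ and no for every $d\ge4$.

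\subsection{Statement of the results}
\begin{theorem}\label{thm1}
Let $F$ be any real-valued $C^\infty$ function near the origin in $\R^3$ with $F(0)=0$. Then $\mu_0(F)=\delta_0(F)$.

If $F$ is not flat, there is a finite collection $\mathcal C^*$ of coordinate systems, depending only on $f$, such that $\delta_0(F)=\min\{\delta_0(F;\Phi):\Phi\in\mathcal C^*\}$. Let $m\in\{1,2,3\}$ be the largest value of $m_0(F;\Phi)$ over the $\Phi\in\mathcal C^*$ that attain this minimum.
\begin{enumerate}[(a)]
\item On some neighborhood $U$ of the origin,
\[ V(F,\e;U)\le C\e^{\delta_0(F)}\bigl(\log\tfrac1\e\bigr)^{m-1},\qquad 0<\e\le\tfrac12. \]
\item Some smooth function with Taylor series $f$ satisfies the reverse inequality, for small $\e$, on every neighborhood of the origin.
\end{enumerate}
\end{theorem}

In higher dimensions a second invariant appears. Let $\mathcal P_N$ be the space of real polynomials of degree at most $N$ in $d$ variables. Let $j^NF(x)\in\mathcal P_N$ be the Taylor polynomial of $y\mapsto F(x+y)$. For $p\in\mathcal P_N$ define
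\begin{equation}\label{vN}
v_N(p,\e):=|\{y:|p(y)|\le\e,\ |y|^N\le\e\}|,\qquad
\sigma_N(p):=\liminf_{q\to p,\ \e\to0}\frac{\log v_N(q,\e)}{\log\e},
\end{equation}
where $q$ ranges over $\mathcal P_N$. Thus $\sigma_N(p)$ is the growth rate of sublevel sets that holds uniformly near $p$. It takes finitely many values, each on a semialgebraic set (Lemma \ref{lem-sigma}). It therefore makes sense for polynomials with coefficients in $\R[[t]]$. A \emph{formal arc} is a nonzero element $\gamma$ of $(t\R[[t]])^d$, and we set
\[ \tau_0(f):=\inf\{\sigma_N(j^Nf(\gamma)):N\ge1,\ \gamma\text{ a formal arc}\}. \]
We write $\lct(f)$ for the complex log canonical threshold of $f$, recalled in \S\ref{sec-lct}.

\begin{theorem}\label{thm2}
Let $d\ge1$ and $f\ne0$, and write $\delta_0=\delta_0(F)$, $\tau_0=\tau_0(f)$. Let $\mathcal M(f)$ be the set of critical integrability indices of all smooth functions with Taylor series $f$.
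\begin{enumerate}[(a)]
\item $\mathcal M(f)\subseteq[\min(\delta_0,\tau_0),\delta_0]$, and the left endpoint belongs to $\mathcal M(f)$.
\item If $\delta_0\le1$, then $\mathcal M(f)$ is this whole interval.
\item Every element of $\mathcal M(f)$ is at least $\lct(f)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If $d\ge4$ and $f=(x_1^2+x_2^2+x_3^2)^2$, then $\delta_0=\frac34$ and $\mathcal M(f)=[\frac12,\frac34]$. Hence \emph{(\ref{formula})} holds for all smooth functions on $\R^d$ if and only if $d\le3$.
\end{corollary}

{\bf Remarks:}
\begin{enumerate}[1.]
\item The infimum $\delta_0(F)$ is unchanged if only the analytic systems of \cite{CGP13} are allowed (Proposition \ref{prop-trunc}). The members of $\mathcal C^*$, however, may be merely smooth. We do not claim that they are shears by roots of $F$, as they are in \cite{CGP13}.
\item Theorem \ref{thm1} shows that no better bound can be read from the Taylor series. The lower bound in (b) can fail for $F$ itself, for instance for $F=x_1^2+e^{-1/x_2^2}$.
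\item By Theorem \ref{thm2}(a), formula (\ref{formula}) holds for all smooth functions with Taylor series $f$ exactly when $\tau_0\ge\delta_0$. By (c), it holds whenever $\lct(f)=\delta_0$.
\item Several ideas are borrowed. Replacing a smooth function by Taylor polynomials on small cubes is a method of Yomdin \cite{Yom87}. Karpushkin's stability theorem \cite{Kar86} was applied to slices of analytic functions in \cite{Gr10}. Lemma \ref{lem-int} is a variant of the integration theorem of \cite{CLR00}. In \S\ref{sec-horns} we use Varchenko's algorithm \cite{Var76,IM11a} and the minimal vectors of Kempf and Ness \cite{KN79}. Corollary \ref{cor} adapts Varchenko's counterexample to semicontinuity \cite{Var76}.
\item We do not treat the oscillation index, which is delicate even for analytic phases \cite{KS25}. When $\delta_0>1$ the set $\mathcal M(f)$ need not be an interval (\S\ref{sec-ex}), and we do not describe it completely.
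\end{enumerate}

\subsection{Layout}
\S\ref{sec-review} collects the algebraic tools, and \S\ref{sec-newton} treats Newton data of smooth functions. The main analytic step is Proposition \ref{prop-transfer}, which compares a smooth function with its Taylor polynomial at the cost of only a constant factor. In three variables it applies outside finitely many thin horns, which are handled in \S\ref{sec-horns}. Theorems \ref{thm1} and \ref{thm2} are proved in \S\ref{sec-pf1} and \S\ref{sec-pf2}. Examples, including the proof of Corollary \ref{cor}, are in \S\ref{sec-ex}.

\section{A brief review of semialgebraic and formal geometry}\label{sec-review}

\subsection{Notation}
For points, $|x|$ is the maximum norm and $\|x\|$ the Euclidean norm. For multi-indices and weights, $|w|$ is the sum of the entries. For polynomials, $\|p\|$ is the largest absolute value of a coefficient. We write $A\asymp B$ for $A\lesssim B\lesssim A$, and
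\[ L(\e):=\log(2+1/\e),\qquad A_kg(x):=\max_{|\alpha|\le k}|\partial^\alpha g(x)|. \]
Smooth germs are extended by a cutoff when convenient. By Borel's lemma every formal series has a smooth representative.

Let $\K$ be the real closed field of formal Puiseux series in $t$, ordered so that $t$ is a positive infinitesimal. For a semialgebraic set $S$, we let $S(\K)$ be the set defined over $\K$ by the same conditions. A \emph{reparametrization} is a substitution $t\mapsto\phi(t)$ with $0<\phi\in t\R[[t]]$. It embeds the ordered field $\R((t))$ in itself, so it does not affect membership in $S(\K)$.

We use the following facts from \cite{BCR98}: the Tarski--Seidenberg principle, curve selection, the \L ojasiewicz inequality, and the fact that a semialgebraic function of $s>0$ is zero or comparable to a power of $s$ near $0$. We also use that a closed semialgebraic set is a finite union of sets $\{Q_1\ge0,\dots,Q_r\ge0\}$ with polynomials $Q_i$.

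\subsection{Formal arcs}
\begin{theorem}[\cite{Las76}; see {\cite[Ch.\ VII]{ABR96}}]\label{thm-las}
Let $\mathfrak q$ be a prime ideal of $\R[[x_1,\dots,x_d]]$, and fix an ordering of the quotient domain. Given finitely many series $q_i$, there is $\gamma\in(t\R[[t]])^d$ such that each $q_i(\gamma)$ has the same sign ($+$, $0$ or $-$) as the class of $q_i$.
\end{theorem}

\begin{lemma}\label{lem-arc}
Let $H$ be a smooth map from a neighborhood of $0\in\R^d$ to $\R^J$, with Taylor series $\widehat H$. Let $S\subseteq\R^J$ be closed and semialgebraic. The following are equivalent.
\begin{enumerate}[(i)]
\item For some $M$, $\dist(H(x),S)\ge|x|^M$ for all small $x\neq0$.
\item No formal arc $\gamma$ satisfies $\widehat H(\gamma)\in S(\K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $S=\{Q_1\ge0,\dots,Q_r\ge0\}$. If (i) fails, there are nonzero points $x_n\to0$ with $Q_i(H(x_n))\ge-C|x_n|^n$. Fix a nonprincipal ultrafilter on $\mathbb N$. Call a series $q$ positive if, for some $M$, a smooth representative of $q$ is at least $|x_n|^M$ at $x_n$ for a set of $n$ in the ultrafilter. The series $q$ with neither $q$ nor $-q$ positive form a prime ideal, and the quotient is ordered. In it, $Q_i(\widehat H)\ge0$ and $\|x\|^2>0$. Theorem \ref{thm-las} then shows that (ii) fails.

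If (ii) fails for $\gamma$, take a smooth representative $\tilde\gamma$. For $t>0$ we have $Q_i(H(\tilde\gamma(t)))\ge-O(t^\infty)$. The \L ojasiewicz inequality gives $\dist(H(\tilde\gamma(t)),S)=O(t^\infty)$, so (i) fails.
\end{proof}

\subsection{Integrals of semialgebraic functions}
We need the preparation theorem \cite{LR97,DS02} in the following form. Let $\phi_i(a,y)\ge0$ be finitely many semialgebraic functions, with $a$ a vector of parameters and $y\in\R$. Then their domain splits into finitely many graphs over $a$ and finitely many semialgebraic families of intervals. On each family,
\[ \phi_i(a,y)\asymp c_i(a)|y-\theta(a)|^{r_i}, \]
where $r_i\in\mathbb Q$, the functions $c_i,\theta$ are semialgebraic, and $\theta(a)$ lies outside the interval. (One obtains a common center $\theta$ by choosing the nearest of the individual centers.)

Let $\mathcal L$ be the class of measurable functions that are comparable to a finite sum of terms
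\begin{equation}\label{term}
\phi\prod_{i=1}^A\log\psi_i,\qquad A\ge0,\quad \phi\ge0\text{ and }\psi_i\ge2\text{ semialgebraic}.
\end{equation}

\begin{lemma}\label{lem-int}
Let $u(a,y)\in\mathcal L$ with $y\in\R^n$. Suppose that each $u(a,\cdot)$ is bounded and has bounded support.
\begin{enumerate}[(a)]
\item The function $a\mapsto\int u(a,y)\,dy$ belongs to $\mathcal L$.
\item If $u=0$ for $|y|>\frac12$, then, with $C$ independent of $a$,
\[ \int u(a,y)\,dy\le C\sup_{0<\sigma\le1/2}\int_{\sigma^2\le|y|\le\sigma}u(a,y)\,dy. \]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) it suffices to treat $n=1$ and a single term (\ref{term}). Prepare $\phi$ and the $\psi_i$. On each family of intervals, $s=|y-\theta(a)|$ ranges over an interval $(\alpha,\beta)$. The term is comparable to $c(a)s^{r-1}\prod\ell_i(\log s)$, where $\ell_i(\log s)=\log(c_i(a)s^{r_i})\ge\log2$. We may suppose $c(a)>0$; then $\alpha=0$ is possible only if $r>0$.

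Define a subinterval $I^*$ as follows. If $\beta\le2\alpha$, it is $(\alpha,\beta)$. Otherwise it is $(\beta/2,\beta)$ when $r>0$ and $(\alpha,2\alpha)$ when $r<0$. When $r=0$ it is the middle half of $(\alpha,\beta)$ on the logarithmic scale. The $\ell_i$ are affine, bounded below, and have fixed slopes. Hence the integral over $(\alpha,\beta)$ is comparable to the integral over $I^*$, and on $I^*$ each $\ell_i$ is comparable to its value at the geometric midpoint. Also $\int_{I^*}s^{r-1}ds$ is comparable either to a semialgebraic function or to $\log(\beta/\alpha)$ with $\beta/\alpha>2$. This proves (a).

For (b), integrate first over the faces of the cube $|y|=\rho$. By (a), this leaves a function of $(a,\rho)$ in $\mathcal L$. Repeat the argument above, preparing $1/\rho$ together with the $\psi_i$. Then $\log(1/\rho)$ is comparable to a constant on each $I^*$. So each of the corresponding intervals in $\rho$ is covered by boundedly many intervals $[\sigma^2,\sigma]$.
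\end{proof}

\begin{lemma}\label{lem-log}
Let $u(q,\e)\in\mathcal L$ be defined on $\mathcal B\times(0,\frac12]$.
\begin{enumerate}[(a)]
\item If $u$ is bounded, then $\phi\lesssim u\lesssim\phi L(\phi)^A$ for some $A$ and some semialgebraic $\phi$.
\item Suppose that $\mathcal B$ is compact and $u\lesssim L(\e)$. Then there is a closed semialgebraic set $T\subseteq\mathcal B$, disjoint from every relatively open set over which $u$ is bounded, such that $u(q,\e)\lesssim L(\dist(q,T))^A$ for $q\notin T$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one term (\ref{term}). Put $\psi=\max_i\psi_i$, or $\psi=2$ if $A=0$. In (a), $\sup\{\psi:\phi\ge s\}$ is a finite semialgebraic function of $s$. Hence $\psi\lesssim\phi^{-C}$, and the claim follows.

In (b), $\sup_q\phi(q,\e)$ is semialgebraic and $O(L(\e))$, hence bounded. Consider the points $q$ such that, for some $s>0$, the function $\psi$ is unbounded on $\{\phi\ge s\}$ over every neighborhood of $q$. Let $T$ be their closure. It is semialgebraic, and $u$ is unbounded near each of its points. By compactness, $\sup\{\psi:\phi\ge s,\ \dist(q,T)\ge s\}$ is finite, and so is $O(s^{-C})$. Thus $\log\psi\lesssim L(\phi)+L(\dist(q,T))$. Since $\phi L(\phi)^A$ is bounded, (b) follows.
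\end{proof}

\subsection{Karpushkin's theorem}\label{sec-forms}
Let $\kappa=(\kappa_1,\kappa_2)$ be a positive rational weight. A \emph{$\kappa$-form} is a nonzero polynomial, over $\R$ or $\K$, whose monomials $x^iy^j$ all satisfy $\kappa_1i+\kappa_2j=1$. Suppose that $\kappa_1\le\kappa_2$, and write $\kappa_2/\kappa_1=r/s$ in lowest terms. Over the algebraic closure, a $\kappa$-form is a constant times a product of powers of $x$, $y$ and binomials $y^s-cx^r$. We call these factors its \emph{roots}. A root is \emph{real} if it is defined over the ground field.

If $y^s-cx^r$ has multiplicity $l$, then $ls\kappa_2\le1$, and so $l|\kappa|\le1/r+1/s$. If it is not real, its conjugate is also a root and $2ls\kappa_2\le1$. Hence:
\begin{enumerate}[(R1)]
\item a binomial root of multiplicity at least $1/|\kappa|$ has $s=1$;
\item a nonreal root has multiplicity at most $1/|\kappa|$.
\end{enumerate}
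A $\kappa$-form is \emph{semistable} if all its real roots have multiplicity at most $1/|\kappa|$. It is \emph{stable} if these multiplicities are all less than $1/|\kappa|$.

\begin{definition}
The following are the \emph{model polynomials}, with their \emph{types} $(\delta,\nu)$:
\begin{itemize}
\item monomials $cx^jy^l$ with $j<l$, of type $(1/l,1)$;
\item stable $\kappa$-forms, of type $(|\kappa|,1)$;
\item semistable $\kappa$-forms that are not stable, such as $cx^ly^l$, of type $(|\kappa|,2)$.
\end{itemize}
\end{definition}
By (R2), every root of a model polynomial has multiplicity at most $1/\delta$. In particular $\delta\le1$. For a real model polynomial, a dyadic decomposition shows that the sublevel sets in a square about the origin have measure comparable to $\e^\delta L(\e)^{\nu-1}$.

\begin{theorem}[Karpushkin \cite{Kar86}]\label{thm-kar}
Let $p\in\mathcal P_N$ be a real model polynomial of type $(\delta,\nu)$, and let $U$ be a square centered at the origin. Then $V(q,\e;U)\le C\e^\delta L(\e)^{\nu-1}$ for all $\e>0$ and all $q$ in a neighborhood of $p$ in $\mathcal P_N$.
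\end{theorem}
This is a special case of Karpushkin's theorem on analytic perturbations in two variables. See \cite{Gr09} for the version for sublevel sets. The version for oscillatory integrals, stated in \cite[\S1]{IM11b}, implies it by Fourier inversion when $\delta<1$. When $\delta=1$, the origin is a regular point or a nondegenerate critical point of $p$, and the bound is elementary. By homogeneity the size of $U$ is irrelevant.

\section{Newton data of smooth functions}\label{sec-newton}
For a weight $w\ge0$, let $\ord_w$ of a series be the least value of $w\cdot\alpha$ over its exponents $\alpha$. By convex duality,
\[ \delta_0(F;\Phi)=\min_{w\ne0}\frac{|w|}{\ord_w(f\circ\Phi)}, \]
and $m_0(F;\Phi)$ is the dimension of the cone of minimizers. Put
\[ W_\Phi(\e):=\e^{\delta_0(F;\Phi)}L(\e)^{m_0(F;\Phi)-1}. \]

\begin{definition}
A \emph{chart} is a smooth map $\Theta$ defined near $0\in\R^d$, together with multi-indices $b$ and $c\ne0$, such that:
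\begin{enumerate}[(i)]
\item $|\Theta(y)|\asymp|y^c|$;
\item the Jacobian is $\prod y_i^{b_i-1}$ times a nonvanishing smooth function, and $b_i=1$ if $c_i=0$;
\item $\Theta$ is injective on $\mathcal O=\{y:y_i>0\text{ whenever }c_i>0\}$;
\item if $c_i>0$, all derivatives of $\Theta$ restrict to analytic functions on $\{y_i=0\}$.
\end{enumerate}
\end{definition}
A chart gives a coordinate system $\Phi$ by the substitution $y_i=\eta u_i^{1/b_i}$, with $\eta$ a small constant. We call $b\cdot w/\ord_w(f\circ\Theta)$ the \emph{ratio} of $w$. The least ratio is $\delta_0(F;\Phi)$, and therefore
\begin{equation}\label{witness}
\text{if $\nu$ linearly independent weights have ratio $\le\delta$, then }\ \e^\delta L(\e)^{\nu-1}\lesssim W_\Phi(\e).
\end{equation}

\begin{proposition}\label{prop-trunc}
Let $F_N:=|F|+|x|^N$.
\begin{enumerate}[(a)]
\item There is an analytic coordinate system $\Phi_N$, coming from a chart and depending only on $f$ and $N$, such that $\delta_0(F;\Phi_N)\le\mu_0(F_N)$. If $f\ne0$, then $V(F_N,\e;U)\lesssim W_{\Phi_N}(\e)$ for small $U$.
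\item The indices $\mu_0(F_N)$ decrease to $\delta_0(F)$. In particular $\mu_0(F)\le\delta_0(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Q=(j^NF(0))^2+\|x\|^{2N}$, so that $F_N^2\asymp Q$. Apply Hironaka's theorem \cite{Hir64} to the polynomial $\|x\|^2Q$, whose only real zero is the origin. The resolution is an isomorphism over the other real points. It gives finitely many analytic charts that cover the fiber over the origin, on each of which $F_N\circ\Theta\asymp|y^a|$ for some $a$.

Integrating monomials, we get $V(F_N,\e;U)\asymp\e^\delta L(\e)^{\nu-1}$. Here $\delta=\mu_0(F_N)$ is the least of the numbers $b_i/a_i$, and $\nu$ is the largest number of indices $i$ in one chart at which it is attained. In that chart $y^a$ divides $f\circ\Theta$, so $\nu$ of the coordinate vectors have ratio at most $\delta$. This proves (a).

By (a), $\delta_0(F)\le\mu_0(F_N)$. Conversely, let $\Phi$ be any coordinate system and let $w$ have positive entries. The image of the box $\{0<u_i<s^{w_i}\}$ has measure comparable to $s^{|w|}$. On this image, Taylor's theorem gives $|F|\lesssim s^\lambda$ for each $\lambda<\ord_w(f\circ\Phi)$, and $|x|\lesssim s^{\min w_i/R}$. Hence $\mu_0(F_N)\le|w|/\lambda$ for large $N$. Taking the infimum over $\lambda$, $w$ and $\Phi$ proves (b).
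\end{proof}

If $F$ is flat, it follows that $\mu_0(F)=\delta_0(F)=0$. From now on we assume $f\ne0$. Then van der Corput's lemma gives $\mu_0(F)>0$, so all Newton exponents are positive.

\begin{lemma}\label{lem-real}
If $\Phi$ comes from a chart, then there is a smooth function $\widetilde F$ with Taylor series $f$ such that $V(\widetilde F,\e;U)\gtrsim W_\Phi(\e)$ for every neighborhood $U$ of the origin and small $\e$.
\end{lemma}
\begin{proof}
Let $J$ be the ideal generated by the monomials that occur in $f\circ\Theta$. Choose finitely many monomial generators, and let $R$ exceed all their exponents. Taylor's formula in each variable gives
\[ F\circ\Theta=\sum_{\alpha\in\{0,\dots,R\}^d}y^\alpha K_\alpha, \]
where $K_\alpha$ is smooth and depends only on the $y_i$ with $\alpha_i=R$. If $y^\alpha\notin J$, then $K_\alpha$ has zero Taylor series at the origin. By (i) and (iv), the derivatives of $K_\alpha$ are analytic on each hyperplane $\{y_i=0\}$ with $c_i>0$, and so they vanish there. Thus the sum $K$ of the terms with $y^\alpha\notin J$ is $O(|y^c|^\infty)$, together with all its derivatives.

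Let $\chi$ be a cutoff equal to $1$ near $0$. Put $h=(\chi K)\circ\Theta^{-1}$ on $\Theta(\mathcal O)$ and $h=0$ elsewhere. The boundary of $\mathcal O$ is mapped to $0$, and the derivatives of $\Theta^{-1}$ are bounded by negative powers of $|x|\asymp y^c$. Hence $h$ is smooth and flat. For $\widetilde F=F-h$, the function $|\widetilde F\circ\Theta|$ is bounded on $\mathcal O$, near $0$, by a constant times the largest of the generators of $J$.

Write $u_i=e^{-v_i}$. Let $P$ be the polytope of minimizing weights with $\ord_w(f\circ\Phi)=1$. It has dimension $m_0(F;\Phi)-1$. If $C$ is large and $v\in\log(1/\e)P+[C,C+1]^d$, then $\Phi(u)\in U$ and $|\widetilde F(\Phi(u))|\le\e$. These points $u$ form a set of measure comparable to $W_\Phi(\e)$.
\end{proof}

\section{Comparison with Taylor polynomials}\label{sec-compare}
\subsection{The comparison principle}
The next lemma says that, where the order of vanishing is at most $k$, sublevel sets grow at least at the rate $\e^{1/k}$. The constant does not depend on the lower bound $s$ for the derivatives.

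\begin{lemma}\label{lem-mono}
Let $k\ge1$, and let $g$ have $C^{k+1}$ norm at most $K$ on $\{|x|\le1\}$. There are constants $c,C>0$, depending only on $d,k,K$, with the following property. Let $0<s\le\frac14$ and $0<\e\le\eta\le cs^{k+1}$. Let $E\subseteq\{|x|\le\frac12\}$ be a measurable set on which $|g|\le\e$ and $A_kg\ge s$. Then
\[ |E|\le C(\e/\eta)^{1/k}\,\bigl|\{x:\dist(x,E)\le s,\ |g(x)|\le C\eta,\ A_kg(x)\ge s/2\}\bigr|. \]
\end{lemma}
\begin{proof}
Choose finitely many unit vectors $e$ such that $A_kg\lesssim\max_{e,\,j\le k}|\partial_e^jg|$. After splitting $E$, we may assume that $|\partial_e^jg|\gtrsim s$ on $E$ for one pair $(e,j)$. Here $j\ge1$, since $\e\le cs$.

Cut each line parallel to $e$ into intervals $J$ of length $c_1s$. Let $J$ meet $E$, and let $\varphi$ be the restriction of $g$ to the tripled interval $3J$. If $c_1$ is small, then on $3J$ we have $A_kg\ge s/2$ and $|\varphi^{(j)}|\asymp B$ for some $B\gtrsim s$. By Rolle's theorem, $J\cap\{|\varphi|\le\e\}$ has boundedly many components. Let $I$ be the longest. Van der Corput's lemma gives $B|I|^j\lesssim\e$.

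Put $\lambda=(\eta/\e)^{1/k}$. Then $\lambda|I|\lesssim(\eta/s)^{1/j}\le c^{1/k}s$, so the concentric dilate $\lambda I$ lies in $3J$ if $c$ is small. The Taylor polynomial of $\varphi$ of degree $j-1$ at the center of $I$ is $O(\e)$ on $I$, and hence $O(\lambda^{j-1}\e)$ on $\lambda I$. The remainder on $\lambda I$ is $O(B\lambda^j|I|^j)$. Therefore $|\varphi|\lesssim\lambda^j\e\le\eta$ on $\lambda I$, and this interval has length $\gtrsim\lambda|E\cap J|$. Sum over $J$ and use Fubini's theorem.
\end{proof}

\begin{proposition}\label{prop-transfer}
Let $k\ge0$, $M\ge1$ and $N>2M(k+1)$ be integers. Let $\delta>0$ be rational with $k\delta\le1$. Let $g$ have $C^{N+1}$ norm at most $K$ on $\{|x|\le1\}$, and put $p=j^Ng(0)$. There are constants $\rho_0,C>0$, depending only on $d,k,M,N,\delta,K$, such that the set $\Omega=\{|x|\le\rho_0:A_kg(x)\ge|x|^M\}$ satisfies
\[ V(g,\e;\Omega)\le C\e^\delta\sup_{\e\le\eta\le C}\eta^{-\delta}v_N(p,\eta),\qquad 0<\e\le1. \]
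\end{proposition}
\begin{proof}
The part of $\Omega$ where $|x|^N\le\e$ contributes at most $v_N(p,C\e)$. If $k=0$, the rest contributes nothing. Let $k\ge1$.

The rest is covered by the dyadic shells $\rho/2<|x|\le\rho$ with $\e^{1/N}\le\rho\le2\rho_0$. In each shell apply Lemma \ref{lem-mono} to $g$, with $s=(\rho/4)^M$ and $\eta=\rho^N$. This is allowed if $\rho_0$ is small. The set that the lemma produces lies in $\{\rho/4\le|x|\le2\rho\}$. By Taylor's theorem, it also lies in
\[ X=\{\tfrac14\e^{1/N}\le|x|\le4\rho_0:\ |p(x)|\le C|x|^N,\ A_kp(x)\ge c|x|^M\}, \]
where $c,C$ do not depend on $\rho_0$. Since $\delta\le1/k$, the shells together contribute
\begin{equation}\label{shells}
\lesssim\e^\delta\int_X|x|^{-N\delta}\,dx.
\end{equation}

The set $X$ is semialgebraic in $x$ and the parameters $(p,\e)$. By Lemma \ref{lem-int}(b), the integral is at most a constant times its part over $\sigma^2\le|x|\le\sigma$, for some $\sigma$. We may take $\frac14\e^{1/N}\le\sigma\le4\rho_0$.

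Consider a dyadic shell $\rho/2<|x|\le\rho$ with $\sigma^2\le\rho\le2\sigma$. Apply Lemma \ref{lem-mono} again, now to $p$, with $s$ a small multiple of $\rho^M$ and with the two levels $C\rho^N\le C(2\sigma)^N$. This is allowed because $N>2M(k+1)$ and $\sigma$ is small. The part of $X$ in the shell then has measure
\[ \lesssim(\rho/\sigma)^{N\delta}\,\bigl|\{\rho/4\le|x|\le2\rho:|p(x)|\le C'\sigma^N\}\bigr|. \]
Summing over $\rho$, we find that the integral in (\ref{shells}) is $\lesssim\sigma^{-N\delta}v_N(p,C''\sigma^N)$. We may take $C''\ge4^N$, so that $C''\sigma^N\ge\e$.
\end{proof}

\subsection{Smooth families in two variables}
\begin{proposition}\label{prop-2d}
Let $G_t(z)=G(t,z)$ be smooth near the origin in $\R\times\R^2$. Suppose that $G_0=\bar p$ is a model polynomial of type $(\delta,\bar\nu)$.
\begin{enumerate}[(a)]
\item For some neighborhood $U$ of $0\in\R^2$, all small $t$ and all $\e>0$,
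\[ V(G_t,\e;U)\lesssim\e^\delta L(\e)^{\bar\nu-1}. \]
\item Let $p$ be a stable $\kappa$-form over $\K$ with coefficients in $\R[[t]]$, such that $p|_{t=0}=\bar p$ is semistable. There are $M_0$ and $A$, depending only on $p$, with the following property. If the Taylor expansion of $G$ in $t$ agrees with $p$ modulo $t^{M_0}$, then for small $t>0$,
\[ V(G_t,\e;U)\lesssim\e^\delta L(t)^A. \]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $k=\lfloor1/\delta\rfloor$. All roots of $\bar p$ have multiplicity at most $k$. So the derivatives of $\bar p$ of order at most $k$ have no common complex zero outside the origin, and they generate an ideal of finite codimension.

Let $I$ be the ideal of smooth germs in $(t,z)$ generated by the $\partial_z^\alpha G$ with $|\alpha|\le k$. By Malgrange's preparation theorem \cite{Mal66}, the quotient by $I$ is generated over the smooth germs in $t$ by a basis of its reduction modulo $t$. Write $z=(x,y)$, and apply the Cayley--Hamilton theorem to multiplication by $x$ and by $y$. Both are nilpotent modulo $t$. We obtain elements $P(t,x)$ and $Q(t,y)$ of $I$ that are monic polynomials in the second variable and reduce to $x^D$ and $y^D$ at $t=0$. Here $D$ depends only on $\bar p$, and we may assume $D\ge1$.

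Let $Z_t\subset\R^2$ consist of the pairs formed by the real part of a root of $P(t,\cdot)$ and the real part of a root of $Q(t,\cdot)$. It has at most $D^2$ points, and they tend to $0$ with $t$. Near the origin,
\[ A_kG_t(z)\gtrsim|P(t,x)|+|Q(t,y)|\ge\dist(z,Z_t)^D. \]
We may therefore apply Proposition \ref{prop-transfer} about each $\zeta\in Z_t$, with $M=D+1$ and $N$ large. Let $q_{t,\zeta}\in\mathcal P_N$ be the Taylor polynomial of $G_t$ at $\zeta$, written in the variable $z$. Put $u(q,\eta)=\eta^{-\delta}V(q,\eta;[-2,2]^2)$. For small $U$ and $t$ we get
\begin{equation}\label{eq-2d}
V(G_t,\e;U)\lesssim\e^\delta\Bigl(1+\max_{\zeta\in Z_t}\ \sup_{\e\le\eta\le1/2}u(q_{t,\zeta},\eta)\Bigr).
\end{equation}
Since $q_{t,\zeta}\to\bar p$ as $t\to0$, part (a) follows from Theorem \ref{thm-kar}.

For (b), let $\mathcal B\subset\mathcal P_N$ be a closed ball about $\bar p$ on which Theorem \ref{thm-kar} gives $u\lesssim L(\eta)$. By Lemma \ref{lem-int}, $u\in\mathcal L$. Let $T$ be the set given by Lemma \ref{lem-log}(b). By Theorem \ref{thm-kar}, $u$ is bounded near every stable real $\kappa$-form, so $T$ contains no such form. By the Tarski--Seidenberg principle, $p\notin T(\K)$.

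Let $p_t$ be a smooth representative of $p$. Lemma \ref{lem-arc}, applied to $s\mapsto p_{s^2}$, gives $\dist(p_t,T)\ge t^{M_1}$ for some $M_1$ and small $t>0$. Take $M_0=M_1+1$. Then $\|q_{t,\zeta}-p_t\|=O(t^{M_0})$, and hence $u(q_{t,\zeta},\eta)\lesssim L(t)^A$. Insert this in (\ref{eq-2d}).
\end{proof}

\section{Horns and coordinates}\label{sec-horns}
In this section $d=3$. We attach a horn-shaped region and a coordinate system to each formal arc in the zero set of $f$.

\begin{proposition}\label{prop-horn}
Let $\gamma$ be a formal arc with $f(\gamma)=0$. There are an open semialgebraic set $\mathcal T_\gamma\subset\R^3$ and a coordinate system $\Phi_\gamma$ coming from a chart, both depending only on $f$ and $\gamma$, such that:
\begin{enumerate}[(a)]
\item $\gamma\in\mathcal T_\gamma(\K)$;
\item $V(F,\e;\mathcal T_\gamma\cap U)\lesssim W_{\Phi_\gamma}(\e)$ for a small neighborhood $U$ of the origin;
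\item if $f_1^k$ divides $f$, where $k\ge1$ and $f_1(\gamma)=0$, then $\delta_0(F;\Phi_\gamma)\le1/k$.
\end{enumerate}
\end{proposition}

\subsection{Normal forms on slices}
After permuting the variables and reparametrizing, we have $\gamma=(\gamma',\pm t^n)$, where both entries of $\gamma'$ have order at least $n$. Put
\[ g(x,y)=f(\gamma'+(x,y),\pm t^n)\in\R[[t,x,y]]. \]
We regard $g$ as a series in $x,y$ over $\K$. It is nonzero and has no constant term. We will replace $t$ by a power of $t$ finitely many times without comment. Let $\mathcal R$ be the ring of series that, after such a replacement, lie in $t^{-C}\R[[t,t^{-C}x,t^{-C}y]]$ for some $C$. It is closed under substitution of series without constant term.

The first lemma is Varchenko's algorithm. We repeat the proof because we must keep track of the coefficients.

\begin{lemma}\label{lem-var}
After possibly interchanging $x$ and $y$, and after a shear $y\mapsto y+\psi(x)$ with $\psi\in\mathcal R$ and $\psi(0)=0$, one of the following holds.
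\begin{enumerate}[(A)]
\item $g$ is divisible by $y^l$, and its Newton polygon has a vertex $(j,l)$ with $j<l$.
\item The Newton polygon has a vertex $(l,l)$.
\item For some $\kappa$ with $\kappa_1\le\kappa_2$, the part of $g$ of lowest $\kappa$-degree is a stable $\kappa$-form.
\end{enumerate}
\end{lemma}
\begin{proof}
If the diagonal meets the boundary of the polygon at a vertex or on an unbounded edge, we have (B) or (A). Otherwise it meets the interior of a compact edge. This edge carries a $\kappa$-form $p$, and we may assume $\kappa_1\le\kappa_2$. If $p$ is stable, we have (C).

Suppose that $p$ is not stable. The roots $x$ and $y$ have multiplicity less than $1/|\kappa|$. So by (R1), $p$ has a real root $y-cx^r$ of multiplicity $l\ge1/|\kappa|$. The shear $y\mapsto y+cx^r$ creates a vertex $(j,l)$ with $j\le l$. If $j=l$, we have (B). If $j<l$, the diagonal meets the new polygon to the right of this vertex, and we repeat the procedure. At each repetition $r$ increases and $l$ does not.

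If the procedure never stops, then $l$ is eventually constant. From then on the forms are $c'x^j(y-cx^r)^l$ with $j$ fixed and $r\to\infty$. The shears converge to some $\psi\in\K[[x]]$ that gives (A). It remains to see that $\psi\in\mathcal R$. After one of these late shears,
\[ x^{-j-r}(\partial_y^{l-1}g)(x,x^ry')=l!\,c'y'+O(x), \]
and this series belongs to $\mathcal R$. The remaining part of $\psi$ is $x^ry'(x)$, where $y'(x)=O(x)$ is its unique root. Substitute $t^{C_1}y'$ for $y'$ and $t^{C_2}x$ for $x$, with $C_2\gg C_1\gg1$, and divide by $l!\,c't^{C_1}$. We obtain an element of $\R[[t,x,y']]$ that is congruent to $y'$ modulo $t$. The formal implicit function theorem now shows that $y'(x)\in\mathcal R$.
\end{proof}

The form in case (C) may degenerate as $t\to0$. To control this, let $\mathcal G$ be the following group of area-preserving maps, which preserve $\kappa$-degrees. If $\kappa_1=\kappa_2$, it is $SL_2$. Otherwise it consists of the maps $(x,y)\mapsto(\lambda x,\lambda^{-1}y+cx^{\kappa_2/\kappa_1})$, where $c=0$ unless $\kappa_2/\kappa_1$ is an integer.

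\begin{lemma}\label{lem-git}
Let $p_0$ be a stable $\kappa$-form over $\K$. There is $\Lambda\in\mathcal G(\K)$ such that $p_0\circ\Lambda=t^{a_0}p$, where $p$ has coefficients in $\R[[t]]$ and $p|_{t=0}$ is a semistable $\kappa$-form.
\end{lemma}
\begin{proof}
For a stable real form $q$, the area of $\{|q|\le1\}$ is finite and invariant under $\mathcal G$. Hence $\inf_\Lambda\|q\circ\Lambda\|>0$, and some $\Lambda$ satisfies $\|q\circ\Lambda\|\le2\|q\circ\Lambda'\|$ for all $\Lambda'\in\mathcal G$. By the Tarski--Seidenberg principle, such a $\Lambda$ exists for $p_0$ over $\K$.

Let $a_0$ be the order in $t$ of $\|p_0\circ\Lambda\|$. Then $\bar p=p|_{t=0}$ is nonzero, and $\|\bar p\circ\Lambda'\|\ge\frac12\|\bar p\|$ for all real $\Lambda'$. Suppose that $\bar p$ had a real root of multiplicity greater than $1/|\kappa|$. By (R1), a real element of $\mathcal G$ would move it to a coordinate axis, say to the factor $y$. Every monomial $x^iy^j$ would then have $j>1/|\kappa|$, and hence $i<j$. The maps $(x/s,sy)$ with $s\to0$ would send the form to $0$, which is a contradiction.
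\end{proof}

\subsection{Proof of Proposition \ref{prop-horn}}
Apply Lemma \ref{lem-var}. In cases (A) and (B), choose $\kappa$ so that the part of $g$ of lowest degree is the monomial at the given vertex and is a $\kappa$-form, and let $\Lambda$ be the identity. In case (C), take $\Lambda$ from Lemma \ref{lem-git}. In all cases, after composing with $\Lambda$, the part of lowest degree is $t^{a_0}p$. Here $p$ is a model polynomial over $\K$ of some type $(\delta,\nu)$, and $\bar p=p|_{t=0}$ is a real model polynomial of type $(\delta,\bar\nu)$. In cases (A) and (B), $\bar\nu=\nu$. If $\bar\nu=2$ in case (C), we compose $\Lambda$ with a real shear so that $(1/\delta,1/\delta)$ is a vertex of the Newton polygon of $\bar p$.

There are now $\nu$ independent weights $w\ge0$ with $|w|/\ord_wg=\delta$. Likewise there are $\bar\nu$ independent weights with $|w|/\ord_w\bar p=\delta$. Indeed, take $(0,1)$ in case (A), take two weights in the normal cone at a vertex on the diagonal, and take $\kappa$ for a stable form.

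\smallskip
\emph{The chart.} Let $\kappa^*$ be a positive multiple of $\kappa$ with integer entries, and let $R$ be a large integer. Make the last substitution $(x,y)\mapsto(t^{R\kappa_1^*}x,t^{R\kappa_2^*}y)$. Choose smooth representatives for $\gamma'$ and for the series that define $\Lambda$ and $\psi$, with $\psi$ still vanishing at $x=0$. Let $\Xi_t$ be the resulting composite of all our substitutions. For small $t>0$ it is a diffeomorphism of the plane that fixes the origin. Put
\[ \Psi(t,z)=(\gamma'(t)+\Xi_t(z),\pm t^n). \]
Since $\psi\in\mathcal R$, for large $R$ the map $\Xi_t(z)$ is smooth in $(t,z)$ and is $O(t^n)$. Its Taylor coefficients in $t$ are polynomials in $z$. Its Jacobian is $t^{b-n}$ times a nonvanishing smooth function, for some $b>n$. So $\Psi$ is a chart, with multi-indices $(b,1,1)$ and $(n,0,0)$. Let $\Phi_\gamma$ be its coordinate system.

Before the last substitution, $g$ belongs to $\mathcal R$. A monomial whose $\kappa^*$-degree exceeds that of $p$ by $E\ge1$ therefore acquires, relative to $p$, a coefficient of order at least $(R-C)E$. Here $C$ does not depend on $R$. It follows that
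\[ F\circ\Psi=t^aG(t,z),\qquad a\ge1, \]
where $G$ is smooth and its expansion in $t$ agrees with $p$ modulo $t^{R-C}$. Fix $R$ so large that $G_0=\bar p$ and, in case (C), $R-C\ge M_0$, with $M_0$ as in Proposition \ref{prop-2d}(b).

\smallskip
\emph{The horn.} Let $\gamma^*$ be the truncation of the series $\gamma'$ at degree $2b$, and set
\[ \mathcal T_\gamma=\{(x',\pm t^n):t>0,\ |x'-\gamma^*(t)|<t^{2b}\}. \]
Then (a) holds. Let $U'$ be the neighborhood given by Proposition \ref{prop-2d}. The maps $\Xi_t$ are bounded in $C^2$ and have Jacobian comparable to $t^{b-n}$. By the inverse function theorem, $\Xi_t(U')$ contains a disc about $0$ of radius $ct^{2(b-n)}$. Hence, near the origin, $\mathcal T_\gamma$ lies in $\Psi((0,t_0)\times U')$, and
\begin{equation}\label{horn-int}
V(F,\e;\mathcal T_\gamma\cap U)\lesssim\int_0^{t_0}t^{b-1}V(G_t,\e t^{-a};U')\,dt.
\end{equation}

\smallskip
\emph{The estimate.} We use the trivial bound on $V(G_t,\cdot)$ when $t^a\le\e$, and Proposition \ref{prop-2d} otherwise. There are three cases.
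\begin{enumerate}[1.]
\item If $b/a<\delta$, Proposition \ref{prop-2d}(a) shows that (\ref{horn-int}) is $O(\e^{b/a})$. The weight $(1,0,0)$ has ratio $b/a$.
\item If $b/a=\delta$, the same estimate gives $O(\e^\delta L(\e)^{\bar\nu})$. Let $w$ be one of the $\bar\nu$ weights chosen for $\bar p$. For small $\theta\ge0$, the weight $(1,\theta w)$ has ratio
\[ \frac{b+\theta|w|}{a+\theta\ord_w\bar p}=\delta. \]
This gives $\bar\nu+1$ independent weights of ratio $\delta$.
\item If $b/a>\delta$, then $\int_0^1t^{b-1-a\delta}L(t)^A\,dt<\infty$. Use Proposition \ref{prop-2d}(a) in cases (A) and (B), and Proposition \ref{prop-2d}(b) in case (C). We get $O(\e^\delta L(\e)^{\nu-1})$. If $w$ is one of the $\nu$ weights chosen for $g$, then $(0,w)$ has ratio $\delta$.
\end{enumerate}
In each case (b) follows from (\ref{witness}).

Finally, the weights $(0,w)$ always have ratio $\delta$, so $\delta_0(F;\Phi_\gamma)\le\delta$. Under the hypothesis of (c), $g$ is divisible by the $k$th power of a series without constant term. Taking parts of lowest degree, we see that $p$ has a root of multiplicity at least $k$. Hence $k\le1/\delta$, which proves (c). \qed

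\section{Proof of Theorem \ref{thm1}}\label{sec-pf1}
Flat functions were treated in \S\ref{sec-newton}, so let $f\ne0$. Factor $f$ in $\R[[x_1,x_2,x_3]]$. Let $k$ be the largest multiplicity of an irreducible factor that vanishes on some formal arc, and let $k=0$ if there is no such factor. Let $I$ be the ideal generated by the derivatives of $f$ of order at most $k$. We call a formal arc \emph{singular} if $I$ vanishes on it.

\begin{lemma}
Up to reparametrization, there are only finitely many singular arcs.
\end{lemma}
\begin{proof}
A prime of height one that contains $I$ is generated by a factor of $f$ of multiplicity greater than $k$. By the choice of $k$, it vanishes on no arc. The series that vanish on a singular arc form a nonmaximal prime $\mathfrak p\supseteq I$. It contains a minimal prime of $I$, which must have height two and so equals $\mathfrak p$. Thus there are finitely many possibilities for $\mathfrak p$.

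The quotient by $\mathfrak p$ is a complete local domain of dimension one that embeds in $\R[[t]]$. Its normalization is therefore isomorphic to $\R[[s]]$, and every arc with kernel $\mathfrak p$ factors through it. So there are two such arcs up to reparametrization, according to the sign of $s$.
\end{proof}

Let $\gamma_1,\dots,\gamma_J$ represent the singular arcs. If $k\ge1$, add to the list an arc on which a factor of multiplicity $k$ vanishes. Let $\mathcal T$ be the union of the horns $\mathcal T_{\gamma_i}$. Apply Lemma \ref{lem-arc} to
\[ H(x)=\bigl(x,(\partial^\alpha F(x))_{|\alpha|\le k}\bigr),\qquad S=(\R^3\setminus\mathcal T)\times\{0\}. \]
Condition (ii) holds because every singular arc lies in $\mathcal T(\K)$. Hence, for some integer $M$,
\begin{equation}\label{loj}
A_kF(x)\ge|x|^M\qquad\text{for all small }x\notin\mathcal T.
\end{equation}
After increasing $M$ by one, the same exponent works for every smooth function with Taylor series $f$.

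Put $N=2M(k+1)+1$. Let $\mathcal C^*$ consist of the systems $\Phi_{\gamma_i}$ and the system $\Phi_N$ of Proposition \ref{prop-trunc}. It depends only on $f$. Let $\delta^*$ be the least Newton exponent in $\mathcal C^*$, and let $m$ be the largest value of $m_0(F;\Phi)$ among the systems that attain it. Then $\delta^*$ is a positive rational number, and $k\delta^*\le1$ by Proposition \ref{prop-horn}(c). Also $W_\Phi(\e)\lesssim\e^{\delta^*}L(\e)^{m-1}$ for each $\Phi\in\mathcal C^*$.

By Proposition \ref{prop-horn}(b), the horns contribute $O(\e^{\delta^*}L(\e)^{m-1})$ to $V(F,\e;U)$. Outside the horns, (\ref{loj}) lets us apply Proposition \ref{prop-transfer} with $\delta=\delta^*$. For small $\eta$, Proposition \ref{prop-trunc}(a) gives
\[ v_N(j^NF(0),\eta)\le V(F_N,C\eta;U)\lesssim\eta^{\delta^*}L(\eta)^{m-1}. \]
For the remaining $\eta\le C$ the resulting bound on $v_N$ is trivial. Altogether,
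\[ V(F,\e;U)\lesssim\e^{\delta^*}L(\e)^{m-1}. \]
Combined with Proposition \ref{prop-trunc}(b), this gives $\delta^*\le\mu_0(F)\le\delta_0(F)\le\delta^*$. So these numbers are equal, and (a) holds. Part (b) is Lemma \ref{lem-real}, applied to a system that attains both $\delta^*$ and $m$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec-pf2}
The dimension $d$ is now arbitrary. Write $S_{N,\mu}=\{p\in\mathcal P_N:\sigma_N(p)\le\mu\}$.

\begin{lemma}\label{lem-sigma}
The function $\sigma_N$ takes finitely many values, and the sets $S_{N,\mu}$ are closed and semialgebraic. Given $R$ and a rational $\mu>0$, there are $\theta,A>0$ such that, for small $\e$,
\[ v_N(p,\e)\lesssim\e^\mu L(\e)^A\qquad\text{whenever }\|p\|\le R\text{ and }\dist(p,S_{N,\mu})>\e^\theta. \]
\end{lemma}
\begin{proof}
By Lemmas \ref{lem-int} and \ref{lem-log}(a), there is a semialgebraic function $\phi(p,\e)$ with $\phi\lesssim v_N\lesssim\phi L(\phi)^A$. We may replace $v_N$ by $\phi$ in the definition of $\sigma_N$. As $\e\to0$, the function $\sup_{\|q-p\|\le r}\phi(q,\e)$ is comparable to a power $\e^{e(p,r)}$, where $e=\infty$ is allowed. By the preparation theorem, $e$ takes finitely many values, each on a semialgebraic set. The same then holds for $\sigma_N(p)=\lim_{r\to0}e(p,r)$. The sets $S_{N,\mu}$ are closed because $\sigma_N$ is lower semicontinuous.

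Consider the polynomials $p$ with $\|p\|\le R$ and $\phi(p,\e)\ge\e^\mu$. Their limit points as $\e\to0$ lie in $S_{N,\mu}$. So their greatest distance from $S_{N,\mu}$ is a semialgebraic function of $\e$ that tends to $0$. It is therefore at most $\e^\theta$ for some $\theta>0$.
\end{proof}

A bounded set $E$ can be covered by $O(\e^{-d/N})$ cubes of radius $\e^{1/N}$ with centers in $E$. On each cube, $F$ differs from its Taylor polynomial by $O(\e)$. Hence
\begin{equation}\label{cover}
V(F,\e;E)\lesssim\e^{-d/N}\sup_{x\in E}v_N(j^NF(x),C\e).
\end{equation}

\subsection{Proof of part (a)}
The upper bound is Proposition \ref{prop-trunc}(b). For the lower bound, fix $N$ and a rational $\mu$ with $0<\mu<\tau_0$. By Lemma \ref{lem-arc}, $\dist(j^NF(x),S_{N,\mu})\ge|x|^M$ near the origin, for some $M$. Take $N'>M/\theta$. Apply (\ref{cover}) and Lemma \ref{lem-sigma} on the set where $|x|^{N'}\ge\e$. This gives
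\[ V(F,\e;U)\lesssim\e^{\mu-d/N}L(\e)^A+V(F_{N'},2\e;U). \]
Since $\mu_0(F_{N'})\ge\delta_0$, we obtain $\mu_0(F)\ge\min(\mu-d/N,\delta_0)$. Now let $N\to\infty$ and $\mu\to\tau_0$.

It remains to attain the left endpoint when $\tau_0<\delta_0$. Let $\mu_n$ decrease strictly to $\tau_0$. For each $n$, choose $N$ and $\mu'<\mu_n$ such that $j^Nf(\gamma)\in S_{N,\mu'}(\K)$ for some formal arc $\gamma$. By Lemma \ref{lem-arc}, for every $M$ there are arbitrarily small points $x_n\ne0$ at which $j^NF(x_n)$ is within $|x_n|^M$ of $S_{N,\mu'}$. By the definition of $\sigma_N$, there are then polynomials $q$ within $2|x_n|^M$ of $j^NF(x_n)$ and arbitrarily small $\e$ with $v_N(q,\e)\ge\e^{(\mu'+\mu_n)/2}$.

Let $B_n=\{|x-x_n|\le|x_n|/2\}$, and let $\chi$ be a cutoff supported in $\{|x|<\frac12\}$ and equal to $1$ near $0$. Put
\[ h_n(x)=\chi\Bigl(\frac{x-x_n}{|x_n|}\Bigr)\bigl(q-j^NF(x_n)\bigr)(x-x_n). \]
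Then $j^N(F+h_n)(x_n)=q$. We choose $M$ large, then $x_n$ small, and then $\e$ small. In this way we can arrange that $|x_n|<|x_{n-1}|/4$, that $\|h_n\|_{C^n}\le|x_n|^n$, and that
\[ V(F+h_n,\e_n;B_n)\ge\e_n^{\mu_n}\qquad\text{for some }\e_n<1/n. \]
The cubes $B_n$ are disjoint, and $h=\sum h_n$ is smooth and flat. For every $\mu>\tau_0$,
\begin{equation}\label{blow}
\int_{B_n}|F+h_n|^{-\mu}\ge\e_n^{\mu_n-\mu}\longrightarrow\infty.
\end{equation}
Hence $\mu_0(F+h)\le\tau_0$, and equality holds by the lower bound.

\subsection{Proof of part (b)}
We may assume that $\tau_0<\delta_0\le1$. Then $f$ vanishes on some formal arc, so $d\ge2$.

We first attain $\delta_0$. Let $\lambda_n$ increase strictly to $\delta_0$. By Proposition \ref{prop-trunc}(b), there are radii $r_n\downarrow0$ with $\int_{|x|\le r_n}F_n^{-\lambda_n}\le2^{-n}$. A sum of dyadic bump functions with rapidly decreasing heights gives a smooth flat function $h_0$ such that $h_0\ge|x|^n$ for $r_{n+1}\le|x|\le r_n$. Then $(|F|+h_0)^{-\lambda}$ is integrable near $0$ for every $\lambda<\delta_0$. Since such $\lambda$ are less than $1$,
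\[ \int_1^2|F+sh_0|^{-\lambda}\,ds\lesssim(|F|+h_0)^{-\lambda}. \]
Thus $\mu_0(F+sh_0)=\delta_0$ for almost every $s\in[1,2]$. By Sard's theorem for $-F/h_0$, we can also arrange that $F+sh_0$ has nonzero gradient at its zeros other than the origin. We replace $F$ by this function.

Now let $\tau_0<\mu<\delta_0$, and construct $h_n$ and $B_n$ as above for the new $F$. Write $I_n(g)=\int_{B_n}|g|^{-\mu}$. By (\ref{blow}), $I_n(F)<1<I_n(F+h_n)$ for large $n$. Let $\beta_n$ be a cutoff supported inside $B_n$ and equal to $1$ on a neighborhood $O$ of the support of $h_n$. For a small polynomial $Q\in\mathcal P_2$, put
\[ g_\theta=F+\theta h_n+\beta_nQ,\qquad 0\le\theta\le1. \]
In $B_n\setminus O$, the zeros of $g_\theta$ are regular. The 2-jets with vanishing value, gradient and Hessian determinant form a set of codimension $d+2$, whereas $(\theta,x)$ has $d+1$ components. So for almost every $Q$, each zero of each $g_\theta$ in $O$ is regular or a nondegenerate critical point.

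The Morse lemma with parameters now gives $V(g_\theta,\e;B_n)\lesssim\e L(\e)$ uniformly in $\theta$. Since $\mu<1$, the functions $|g_\theta|^{-\mu}$ are uniformly integrable, and $I_n(g_\theta)$ is continuous in $\theta$. If $Q$ is small enough, the same reasoning gives $I_n(g_0)<1$, and Fatou's lemma gives $I_n(g_1)>1$. We may also assume that $\|\beta_nQ\|_{C^n}\le|x_n|^n$. Choose $\theta$ with $I_n(g_\theta)=1$.

Making this change on $B_n$ for every large $n$ produces a smooth function $\widetilde F$ with Taylor series $f$ and $I_n(\widetilde F)=1$. Hence $\mu_0(\widetilde F)\le\mu$. For $\lambda<\mu$, H\"older's inequality gives
\[ \sum_n\int_{B_n}|\widetilde F|^{-\lambda}\le\sum_n|B_n|^{1-\lambda/\mu}<\infty. \]
Off these cubes $\widetilde F=F$. So $\mu_0(\widetilde F)=\mu$.

\subsection{Proof of part (c)}\label{sec-lct}
For a polynomial $p$, let $\lct(p)$ be the supremum of those $c$ for which $|p|^{-2c}$ is integrable near $0\in\mathbb C^d$. For a formal series, $\lct(f)=\lim_N\lct(j^Nf(0))$; see \cite[\S3]{Kol08}. We use the theorem of Demailly and Koll\'ar \cite{DK01}: if $c<\lct(p)$, then the integral of $|q|^{-2c}$ over a fixed complex neighborhood of $0$ is bounded for all complex polynomials $q$ of degree at most $N$ close to $p$.

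We claim that $\sigma_N(p)\ge\lct(p)$. Otherwise choose rational numbers $\mu,c$ with $\sigma_N(p)<\mu<c<\lct(p)$. Apply curve selection to the set $\{\phi\ge\e^\mu\}$ from the proof of Lemma \ref{lem-sigma}. We obtain a real-analytic curve $(q_s,\e(s))$ with $q_0=p$, $\e(s)\asymp s^e$ for some $e\ge1$, and $v_N(q_s,\e(s))\gtrsim\e(s)^\mu$ for small $s>0$. If $0<\eta<c-\mu$, it follows that the function
\[ |q_s(y)|^{-c}\,|s|^{\eta-1} \]
is not integrable on any neighborhood of the origin in $\R^{d+1}$. By \cite{DK01} and Fubini's theorem, its square is integrable near the origin in $\mathbb C^{d+1}$.

Take a resolution of $s\,q_s(y)$ that is defined over $\R$. Near a real point over the origin, the function times the Jacobian is comparable to $\prod|y_i|^{e_i}$. The complex integrability forces all $e_i>-1$, and this implies real integrability. This contradiction proves the claim.

If $\mu<\sigma_N(j^NF(0))$, then $v_N(j^NF(x),\e)\le\e^\mu$ for small $x$ and $\e$. By (\ref{cover}) and the claim,
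\[ \mu_0(F)\ge\sigma_N(j^NF(0))-d/N\ge\lct(j^Nf(0))-d/N. \]
Let $N\to\infty$. \qed

\section{Examples}\label{sec-ex}
In this section $d\ge4$ and $x'=(x_1,x_2,x_3)$.

\subsection{Proof of Corollary \ref{cor}}
Let $f=\|x'\|^4$. For $N\ge4$, the sublevel sets of $f+|x|^N$ are comparable to boxes of volume $\e^{3/4+(d-3)/N}$. So $\delta_0=\frac34$ by Proposition \ref{prop-trunc}. One blow-up along $\{x'=0\}$ shows that $\lct(f)=\frac12$.

Let $\omega=e^{-1/x_4^2}$. The function $(\|x'\|^2-\omega)^2$ has Taylor series $f$. It vanishes to second order on a hypersurface that accumulates at the origin, so its index is at most $\frac12$. Theorem \ref{thm2} now gives $\mathcal M(f)=[\frac12,\frac34]$. The cases $d\le3$ of the last assertion are van der Corput's lemma, \cite{Gr06} and Theorem \ref{thm1}. \qed

\subsection{An explicit irrational index}
For real $\alpha>1$, let
\[ F_\alpha(x)=(\|x'\|^2-\omega)^2+\omega^{2\alpha}. \]
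It also has Taylor series $\|x'\|^4$. Let $\frac12<\mu<\frac34$. The integral of $F_\alpha^{-\mu}$ in $x'$ over the shell $\omega/2\le\|x'\|^2\le2\omega$ is comparable to $\omega^{1/2+\alpha(1-2\mu)}$. The integral over the rest of the unit ball is bounded. A power of $\omega$ is integrable in $x_4$ exactly when its exponent is nonnegative. Hence
\[ \mu_0(F_\alpha)=\frac12+\frac1{4\alpha}. \]
For irrational $\alpha$, this is not the Newton exponent of any Puiseux series.

\subsection{The restriction in Theorem \ref{thm2}(b)}
Let $d=4$ and $f=\|x'\|^2$, so that $\delta_0=\frac32$ and $\lct(f)=1$. By the Morse lemma with parameters, every smooth function with this Taylor series becomes $\|x'\|^2+h(x_4)$ in suitable coordinates, with $h$ flat. If $h\ge0$ near $0$, the index is $\frac32$. Otherwise there are regular zeros arbitrarily near the origin, and the index is $1$. So $\mathcal M(f)=\{1,\frac32\}$, and the hypothesis $\delta_0\le1$ cannot be removed.

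\end{document}
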